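\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BV}{\mathbb V}\newcommand{\BL}{\mathbb L}\newcommand{\BD}{\mathbb D}
\newcommand{\BF}{\mathbb F}\newcommand{\BZ}{\mathbb Z}\newcommand{\BX}{\mathbb X}
\newcommand{\CN}{\mathcal N}\newcommand{\CZ}{\mathcal Z}\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}\newcommand{\CV}{\mathcal V}\newcommand{\CS}{\mathcal S}
\newcommand{\CG}{\mathcal G}
\newcommand{\bm}{\mathbf m}\newcommand{\ba}{\mathbf a}\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}\newcommand{\fc}{\mathfrak c}
\newcommand{\si}{\mathsf i}\newcommand{\sq}{\mathsf q}\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
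\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\gr}{gr}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Parahoric arithmetic transfers for all lattices]{Parahoric arithmetic transfers for all lattices of the chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields. A parahoric subgroup of a unitary group for $F/F_0$ is the stabilizer of a lattice chain, and each lattice of the chain gives a family of Kudla--Rapoport divisors. For every parahoric subgroup and every one of these lattices, we prove an arithmetic transfer identity with an explicit test function and no correction term. The rank and the prime $p$ are arbitrary. This extends the theorems of Z.~Zhang and Luo--Mihatsch--Zhang on maximal parahoric levels. The proof is local. We compute the Fourier transform of Kudla--Rapoport divisors along curves and CM points, and we prove an uncertainty principle for a sequence of intersection problems of growing rank.
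\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic Gan--Gross--Prasad conjecture \cite{GGP} and its Fourier--Jacobi variant \cite{Liu} extend the Gross--Zagier formula \cite{GZ} to unitary Shimura varieties of any dimension. In W.~Zhang's approach through relative trace formulas \cite{Z12}, an inert place contributes an identity between the derivative of an orbital integral and an intersection number on a Rapoport--Zink space.
\begin{itemize}
\item At hyperspecial level this is the \emph{arithmetic fundamental lemma}. For odd $p$ it was proved by W.~Zhang \cite{Z21}, Mihatsch--W.~Zhang \cite{MZ} and Z.~Zhang \cite{ZZ}.
\item At other levels one speaks of \emph{arithmetic transfer}; see \cite{RSZ,LRZ} for conjectures and special cases. For the stabilizer of one vertex lattice, Z.~Zhang formulated identities with explicit test functions, and proved them when $p$ is odd and $F_0/\mathbb Q_p$ is unramified \cite[Theorem 1.4]{ZZ}. Luo--Mihatsch--Zhang \cite{LMZ} removed the second condition.
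\end{itemize}
All these proofs in arbitrary rank are global. The case of deeper levels, such as the Iwahori level, is raised in \cite[\S1.4]{ZZ}.

The goal of this paper is to treat all parahoric levels and, at each level, the divisors attached to all lattices of the chain. The inner lattices are the main difficulty. A vector of unit norm in such a lattice need not split off from the other members of the chain, so the usual induction on the rank cannot start.

\subsection{Arithmetic transfers at parahoric levels}
Let $p$ be any prime. Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, with uniformizer $\varpi\in F_0$ and residue fields $\BF_{q^2}/\BF_q$. A \emph{chain} of period $r$ is a sequence of lattices $L_{i-1}\subseteq L_i$ $(i\in\BZ)$ with $L_{i+r}=\varpi^{-1}L_i$. Its \emph{type} is the sequence of jumps $[L_i:L_{i-1}]$, $i\in\BZ/r$.

Let $V$ be a hermitian space of dimension $n\geq1$. Fix a chain $L_\bullet$ in $V$, of type $\bm=(m_i)$, which is \emph{self-dual}: $L_i^\vee=L_{\epsilon-i}$ for some $\epsilon\in\BZ$. Its stabilizer $K$ is an arbitrary parahoric subgroup of $\U(V)$. We do not restrict $\epsilon$, so \emph{any member of the chain may be taken as $L_0$}. Put $t=[L_0^\vee:L_0]\in\BZ$ and $i^*=\epsilon+1-i$. Then $m_i=m_{i^*}$.

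\subsubsection{Geometric side}
Let $\CN=\CN_\bm$ be the Rapoport--Zink space of signature $(1,n-1)$ and level $K$ (\S\ref{sec:RZ}). It carries a chain $X_\bullet$ of formal modules. Let $\BV$ be the space of special quasi-homomorphisms, which is the hermitian space of dimension $n$ not isometric to $V$. For $0\ne u\in\BV$, let $\CZ_i(u)$ be the divisor where $u$ lifts to a homomorphism into $X_i$.

The product $\CN\times\CN$ is singular in general. We replace it by the logarithmic product $\CP$, in the sense of Kato--Saito \cite{KS}. It is regular, and the graph of $g\in\U(\BV)$ lifts to $\Gamma_g:\CN\to\CP$. For regular semisimple $(g,u)\in\U(\BV)\times\BV$, put
\[
\Int(g,u)=\chi\bigl(\CN,\ \CO_{\CZ_0(u)}\otimes^{\BL}\BL\Gamma_g^*\CO_{\Gamma_1}\bigr).
\]

\subsubsection{Analytic side}
Let $V_0$ be the $F_0$-span of an orthogonal basis of $L_0$, and let $S(V_0)=\{\gamma\in\GL(V):\gamma\bar\gamma=1\}$. Put $\eta=(-1)^{v(\cdot)}$. For regular semisimple $y=(\gamma,u_1,u_2)\in S(V_0)\times V_0\times V_0^*$, put
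\[
\Orb(y,f,s)=\eta\bigl(\det(\gamma^iu_1)_{0\le i<n}\bigr)\int_{\GL(V_0)}f(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,\eta(\det h)|\det h|^s\,dh .
\]
The element $y$ \emph{matches} $(g,u)$ if $\gamma$ and $g$ have the same characteristic polynomial and $u_2\gamma^iu_1=(g^iu,u)$ for all $i$.

Let $J\subset\BZ/r$ contain one element of each pair $\{i,i^*\}$ with $i\ne i^*$. Let $\ba=(a_i)$ run over the types with $a_i+a_{i^*}=2m_i$ for all $i$. Choose a chain $\Lambda^\ba_\bullet$ of type $\ba$ in $V_0$ with $\Lambda_0^\ba=\Lambda_0:=L_0\cap V_0$ and $\Lambda^\ba_\epsilon=\Lambda_\epsilon:=L_0^\vee\cap V_0$. Let $K_\ba$ and $S_\ba$ be its stabilizers in $\GL(V_0)$ and $S(V_0)$. Our test function is
\[
f_\bm=\sum_\ba(-1)^{\sum_{i\in J}a_i}\vol(K_\ba)^{-1}\,1_{S_\ba}\otimes1_{\Lambda_0}\otimes1_{\Lambda_\epsilon^*}.
\]

\subsubsection{Explicit transfers and arithmetic transfers}

\begin{theorem}\label{thm:FL}
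The functions $f_\bm$ and $\vol(K)^{-1}1_K\otimes1_{L_0}$ are transfers of each other. That is, their orbital integrals at $s=0$ agree at matching elements, and $\Orb(y,f_\bm,0)=0$ if $y$ matches an element of $\U(\BV)\times\BV$.
\end{theorem}

\begin{theorem}[Main theorem]\label{thm:main}
For every $p$, every self-dual chain and every choice of $L_0$ in it,
\[
\frac{d}{ds}\Big|_{s=0}\Orb(y,f_\bm,s)=-\Int(g,u)\log q
\]
whenever $y$ matches the regular semisimple element $(g,u)\in\U(\BV)\times\BV$.
\end{theorem}

Suppose that the chain is generated by one vertex lattice $L$. Then $f_\bm$ has one term, and the choices $L_0=L$ and $L_0=L^\vee$ give the two identities of \cite[Conjecture 1.3]{ZZ}. The sign in the second identity there comes from using a basis of $L$ in both transfer factors. Thus Theorem \ref{thm:main} contains the semi-Lie identities of \cite{ZZ,LMZ}, from which the group versions are deduced in \cite[\S6.3]{ZZ}. We do not use those results.

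\subsection{The method}
After descent we may replace $g$ by a topologically nilpotent self-adjoint operator $T$. The proof then has four steps.
\begin{enumerate}
\item Both sides are alternating sums of simpler quantities, in which $T$ is required to lower the chain by one step (\S\ref{sec:transfer}, \S\ref{sec:radical}).
\item These quantities depend only on a finite graded module. This gives exact identities between different ranks (\S\ref{sec:moves}). We use them to \emph{raise} the rank.
\item As functions of $u$, the differences between the two sides for $L_0$ and for $L_0^\vee$ are Fourier transforms of each other (\S\ref{sec:Fan}, \S\ref{sec:Fgeo}).
\item By an uncertainty principle, the difference is a combination of counts of vertex lattices of type at most $t$ in $\BV$ (\S\ref{sec:unc}). By duality these types are also at least $t$. But $\BV$ has no vertex lattice of type $t$.
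\end{enumerate}

Several ideas are borrowed. The use of the local Weil representation follows Beuzart-Plessis \cite{BP}, and the pairing of $L$ with $L^\vee$ follows Z.~Zhang \cite{ZZ}. Fourier invariance along vertical curves was found by Li--Zhang \cite{LZ}. Theorem \ref{thm:curves} below is the extension conjectured in \cite[\S8]{ZZ}. Theorem \ref{thm:CM} extends computations of Gross \cite{Gross}, Kudla--Rapoport \cite{KR} and Howard \cite{Ho12}. The moves of \S\ref{sec:moves} are related to the relative Cayley map of \cite{ZZ} and to the automorphisms used in \cite{AGRS}. Deducing Theorem \ref{thm:FL} from the Fourier transform on the Lie algebra is modelled on Kazhdan--Varshavsky \cite{KV}.

\subsection{Further directions}
We treat the unit element of the parahoric Hecke algebra. Our argument does not cover general Hecke correspondences, nor ramified $F/F_0$.

\subsection*{Notations and Conventions}
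Write $O=O_{F_0}$. Let $\breve O$ be the completed maximal unramified extension of $O_F$, with residue field $\BF$. Fix an unramified character $\psi$ of $F_0$. The \emph{parity} of a hermitian space $W$ is that of $v(\det W)$. The Fourier transform $\CF$ on $W$ has kernel $\psi(\tr_{F/F_0}(x,y))$ and uses the self-dual measure. Thus $\CF1_L=\vol(L)1_{L^\vee}$ and $\vol(L)=q^{-[L^\vee:L]}$. We apply $\CF$ to locally integrable functions as distributions.

Multiplying the form by $\varpi$ adds $r$ to $\epsilon$, and repeating lattices in the chain changes nothing. We may therefore assume that
\[
0<\epsilon<r,\qquad \delta:=r-\epsilon,\qquad t=m_1+\dots+m_\epsilon .
\]
For a quantity attached to $L_0$, a superscript $\vee$ denotes the same quantity attached to $L_\epsilon=L_0^\vee$. After multiplying the form by $\varpi$, it becomes a quantity of the first kind, with $(\epsilon,\delta,t)$ replaced by $(\delta,\epsilon,n-t)$.

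\part{Jacquet--Rallis transfers}

\section{Explicit transfers}\label{sec:transfer}

\subsection{Orbital integrals via counting lattices}
Call $P\in O[T]$ \emph{distinguished} if it is monic and congruent to a power of $T$ modulo $\varpi$. Let $R_0$ be an $O$-algebra of rank $n$ which is a product of rings $O'[T]/(P)$, with $O'/O$ unramified and $P$ distinguished. Put $E_0=R_0[1/\varpi]$, $R=R_0\otimes O_F$ and $E=E_0\otimes F$. Let $\xi:E_0\to F_0$ be a linear form such that $\xi(xy)$ is nondegenerate. Let $R_0^\vee$ be the dual lattice, and let $W(\xi)$ be $E$ with the hermitian form $\xi(x\bar y)$. Put
\[
N_\ba(X)=\sum_{\Lambda_\bullet}(-X)^{[\Lambda_0:R_0]},\qquad
O_\bm(X)=\sum_\ba(-1)^{\sum_Ja_i}N_\ba(X).
\]
Here $\Lambda_\bullet$ runs over the chains of $R_0$-lattices of type $\ba$ in $E_0$ with $R_0\subseteq\Lambda_0$ and $\Lambda_\epsilon\subseteq R_0^\vee$. Let $U_\bm$ be the number of self-dual chains of $R$-lattices of type $\bm$ in $W(\xi)$ with $1\in L_0$. It vanishes unless $W(\xi)$ has the parity of $t$.

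Both theorems are trivial unless $\gamma$ has integral characteristic polynomial. In that case take $R=O_F[\gamma]$ and $\xi(b)=u_2bu_1$. The ring $R_0$ of conjugation invariants has the above form, since it is a quotient of the coordinate ring of the norm one torus, a smooth curve over $O$. Unfolding the integral gives
\begin{equation}\label{eq:unfold}
\Orb(y,f_\bm,s)=X^cO_\bm(X),\qquad X=q^s,
\end{equation}
for some $c\in\BZ$. The unitary orbital integral is $U_\bm$.

A \emph{pair} of rank $N\geq0$ is a pair $(P,A)$ in which $P$ is distinguished of degree $N$, and $A\in F_0[T]$ has degree less than $N$ and is prime to $P$. We also write it as $(P,\xi)$ with $\xi=A/P$. It defines $R_0=O[T]/(P)$ and the linear form $\xi(b)=\Res_{P=0}b\,\xi\,dT$. Its parity is that of $W(\xi)$.

For a pair, define $N^+_\ba$ and $U^+_\bm$ by counting only the chains with $T\Lambda_i\subseteq\Lambda_{i-1}$, respectively $TL_i\subseteq L_{i-1}$, for all $i$. Put $\kappa_\bm=(-1)^{\lfloor t/2\rfloor+\lfloor(n-t)/2\rfloor}q^{\sum\binom{m_i}2}$ and
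\begin{equation}\label{eq:Oplus}
O^+_\bm=\kappa_\bm^{-1}\sum_\ba(-1)^{\sum_Ja_i}q^{\sum\binom{a_i}2}N^+_\ba
=(-1)^{\sum_{i=i^*}\lfloor m_i/2\rfloor}\sum_\ba(-q)^{\sum_J(a_i-m_i)^2}N_\ba^+ .
\end{equation}
A \emph{refinement} $\bm'$ of $\bm$ divides each jump into an ordered sum, symmetrically under $i\mapsto i^*$. A jump with $i=i^*$ keeps a central part, which may be zero. All other parts of nonzero jumps are positive. Let $2\rho(\bm')$ be the number of positive non-central parts.

\begin{lemma}\label{lem:Hall}
For every pair,
\[
\kappa_\bm O^+_\bm=\sum_{\bm'}(-1)^{\rho(\bm')}O_{\bm'},\qquad
O_\bm=\sum_{\bm'}(-1)^{\rho(\bm')}\kappa_{\bm'}O^+_{\bm'} .
\]
The same identities hold for $U$. For $U$ they hold separately for the refinements of each $T$-stable chain of type $\bm$.
\end{lemma}

\begin{proof}
Fix $\Lambda_0$ and $\Lambda_\epsilon$. We are then counting flags in two nilpotent $\BF_q[T]$-modules. In the Hall algebra of such modules put $\mathsf H(y)=\sum_M[M]y^{\dim M}$ and $\mathsf E(y)=\sum_aq^{\binom a2}[\BF_q^a]y^a$. This algebra is commutative, and $\mathsf H(y)\mathsf E(-y)=1$ \cite[Ch.~II]{Mac}. An index $i=i^*$ contributes a coefficient of $\mathsf H$ to $O_\bm$ and a coefficient of $\mathsf E$ to $\kappa_\bm O^+_\bm$. Two indices $i\ne i^*$ contribute a coefficient of $\mathsf H_2=\mathsf H(y)\mathsf H(-y)$, respectively of $\mathsf E_2=\mathsf E(y)\mathsf E(-y)$. We have
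\begin{equation}\label{eq:Hall}
\mathsf H_2\mathsf E_2=1,\qquad \mathsf E=\mathsf E_2\mathsf H .
\end{equation}
Expanding $\mathsf H_2^{-1}$ and $\mathsf E_2^{-1}$ as geometric series gives the two identities.

On the unitary side, let $\mathsf H_2$ and $\mathsf E_2$ be the series $\mathsf H(y^2)$ and $\mathsf E(-y^2)$ for $\BF_{q^2}$. They act on functions of hermitian nilpotent modules by summation over isotropic submodules. Let $\mathsf H$ be the function $y^{\dim}$. Let $\mathsf E$ be $(-1)^{\lfloor a/2\rfloor}q^{\binom a2}y^a$ on the module of dimension $a$ with $T=0$, and zero elsewhere. The description of the contributions is unchanged, and \eqref{eq:Hall} still holds. Indeed, the value of $\mathsf E_2\mathsf H$ at $y=1$ is minus the reduced Euler characteristic of the poset of nonzero isotropic subspaces of $\ker T$. If $T\neq0$, then $\ker T$ has a nonzero radical and this poset is contractible. If $T=0$, apply the Solomon--Tits theorem.
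\end{proof}

\subsection{Proof of the transfer identity}
By \eqref{eq:unfold}, the next statement contains Theorem \ref{thm:FL}.

\begin{proposition}\label{prop:FL}
We have $O_\bm(1)=U_\bm$. For pairs we also have $O^+_\bm(1)=U^+_\bm$.
\end{proposition}

\begin{proof}
The second identity follows from the first by Lemma \ref{lem:Hall}. We prove the first by induction on $n$, for all $F_0$ at once. For $n=1$, both sides are $1$ if $v(\xi(1))-t$ is even and nonnegative, and $0$ otherwise.

Take variables $y_i$ with $y_{i^*}=-y_i$ for $i\in J$. Let $G(X,y)$ be the sum of $N_\ba(X)y^\ba$ over all types $\ba$. By commutativity of the Hall algebra, it is even in $y_i$ for $i\in J$. Its coefficients are the $O_\bm$. Both $G$ and the corresponding series of the $U_\bm$ are multiplicative in $R_0$, so we may assume that $R_0=O'[T]/(P)$. Let $d=[O':O]$.

If $d>1$ is odd, then $G$ is the series for $O'$ evaluated at $(X^d,y^d)$. The same holds on the unitary side, and induction applies. If $d$ is even, then $R=R_0\times R_0$. Self-dual chains of $R$-lattices are then the same as chains of $R_0$-lattices, and all signs are $+1$. This leaves the case $d=1$, $n\ge2$.

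Our counts are also the Jacquet--Rallis orbital integrals on $\mathrm{End}(V_0)\times V_0\times V_0^*$ and $\mathrm{Herm}(V)\times V$, with $R_0=O[Y]$. In the test functions, replace the stabilizer of each chain by the lattice $\mathfrak p$ of endomorphisms preserving it. Let $D_\bm$ be the class of the resulting pair of functions, modulo pairs which are transfers of each other. Define $D^+_\bm$ likewise from $\kappa_\bm O_\bm^+(1)$ and $\kappa_\bm U_\bm^+$, using the lattices $\mathfrak p^+$ of endomorphisms lowering the chains. We must show that $D=0$.

By \cite[Theorem 4.17]{Z14}, the Fourier transform in $Y$ with kernel $\psi(\tr YY')$ preserves transfer up to a constant. The constant is the ratio $\eta(\det V)^{n-1}$ of the Weil indices; see \cite[\S3.4]{Ch}. Scaling $Y$ by $\varpi$ changes the transfer factor by $(-1)^{\lfloor n/2\rfloor}$. Hence an operator $\mathsf F$ on our classes is given by the Fourier transform with kernel $\psi(\varpi^{-1}\tr YY')$, multiplied on the unitary side by $(-1)^{\lfloor t/2\rfloor+\lfloor(n-t)/2\rfloor}$. This transform sends $1_{\mathfrak p}$ to $\#(\mathfrak p/\mathfrak p^+)^{1/2}1_{\mathfrak p^+}$. Therefore
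\[
\mathsf FD=q^{n/2}D^+,\qquad \mathsf FD^+=q^{-n/2}D .
\]
Let $\omega$ denote the signed sum over refinements. By Lemma \ref{lem:Hall}, $D=\omega D^+$ and $D^+=\omega D$ on the topologically nilpotent locus. By the cases already treated, $D$ is the sum of the translates of $\omega D^+$ by the $q$ scalars modulo $\varpi$. Apply $\mathsf F$ and restrict to the topologically nilpotent locus. We get $q^{n/2}D^+=q^{1-n/2}D^+$. Hence $D^+=0$, and so $D=0$.
\end{proof}

\section{Fourier transforms of derived orbital integrals}\label{sec:Fan}

Let $P$ be separable, and write $E_0=\prod E_{0,i}$ as a product of fields. Let $e_i$ and $f_i$ be the ramification index and residue degree of $E_{0,i}/F_0$, and put $q_i=q^{f_i}$. Call $i$ \emph{inert} if $f_i$ is odd. Let $W=\prod W_i$ be a hermitian space, free of rank one over $E$, on which $T$ is self-adjoint. A generator $u$ defines $\xi(b)=(bu,u)$. Thus a function of pairs gives a function on almost all of $W$, invariant under the norm one group $E^1$.

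For inert $i$, let $V_i$ be the other hermitian $E_i$-line, and put $W^{(i)}=V_i\times\prod_{j\ne i}W_j$. Define an operator from functions on $W^{(i)}$ to functions on $W$, acting in the $i$-th variable, by
\[
\sK_i\phi(u)=\frac1{1-q_i^{-2}}\int_{V_i}\frac{\phi(y)\,dy}{\max(\|u\|,\|y\|)},\qquad \|y\|=\vol(O_{E_i}y).
\]
Let $\Lambda\subset V_i$ be an $O_{E_i}$-lattice. Summing a geometric series gives
\begin{equation}\label{eq:K}
\sK_i1_\Lambda=\sum_{L}\min\Bigl(1,\frac{\vol\Lambda}{\vol L}\Bigr)1_L,
\end{equation}
where $L$ runs over the $O_{E_i}$-lattices in $W_i$. Write $\partial O=\frac{d}{dX}|_{X=1}O$.

\begin{proposition}\label{prop:Fan}
If $W$ does not have the parity of $t$, then $\partial O^+_\bm$ and $\partial O^{+\vee}_\bm$ are locally integrable on $W$, and
\[
\partial O^+_\bm+q^{-t}\CF(\partial O_\bm^{+\vee})=-\sum_{i\ \mathrm{inert}}f_i\,\sK_i\bigl(U^+_\bm|_{W^{(i)}}\bigr).
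\]
\end{proposition}

\begin{proof}
Identify $\xi$ with an element of $E_0$ by the trace form. First consider one factor, and a Schwartz function $\phi$ on $E_{0,i}^2$. Let $\hat\phi$ be its Fourier transform for the kernel $\psi(\tr(xy'+x'y))$. Define a function on $W_i$ by
\[
J_s\phi(u)=c_s(u)\int_{E_{0,i}^\times}\phi(h^{-1},h\xi)\,\eta(\mathrm{Nm}\,h)|h|^s\,dh .
\]
Here $c_s=|\xi|^{s/2}$ if $i$ is inert. Otherwise $W_i=E_{0,i}^2$, $u=(x,y)$, $\xi=xy$, and $c_s=|x|^s$. For $s$ near $0$ this function is locally integrable and holomorphic in $s$. In the inert case, let $J^-\phi$ be the same function on $V_i$ at $s=0$. We claim that, with $\gamma_i=\eta(\det W_i)$,
\begin{equation}\label{eq:jet}
\gamma_i\CF J_s\hat\phi\equiv J_s\phi+s\log q_i\cdot\sK_iJ^-\phi\pmod{s^2},
\end{equation}
where the last term is omitted in the split case.

In the split case $J_s\phi$ is a weighted integral of the $E_i^1$-translates of $\phi$, and the claim is clear. Let $i$ be inert, with prime $\mathfrak p$ and different $\mathfrak p^d$. Take $\phi=1_{\mathfrak p^a}\otimes1_{\mathfrak p^b}$, so that $\hat\phi=q_i^{-a-b-d}1_{\mathfrak p^{-b-d}}\otimes1_{\mathfrak p^{-a-d}}$. With $l=v_{\mathfrak p}(\xi)-a-b$,
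\[
J_s\phi=(-1)^aq_i^{(a-b)s/2}\sum_{j=0}^l(-1)^jq_i^{(j-l/2)s},\qquad \gamma_i=(-1)^{v_{\mathfrak p}(\xi)+d}.
\]
For $l\geq0$ and modulo $s^2$, the sum is $1$ if $l$ is even, and $-\frac{l+1}2s\log q_i$ if $l$ is odd. In the even case \eqref{eq:jet} is the formula for $\CF1_L$. In the odd case it is \eqref{eq:K}.

It remains to consider $\phi=\phi_1\otimes\phi_2$, where the $\phi_j$ transform under characters of the unit group, at least one of them nontrivial. All terms vanish unless the two characters agree. If they agree, we may assume that $\phi_1,\phi_2$ are supported in valuations $a,b$. Then $J_s=q_i^{(a-b)s/2}J_0$ on both $\phi$ and $\hat\phi$, and $\sK_iJ^-\phi=0$. So \eqref{eq:jet} follows from the case $s=0$, which is the rank one case of \cite[Theorem 4.17]{Z14}. This proves the claim.

Now the chains lowered by $T$ form finitely many $E_0^\times$-orbits. Let $\phi_s$ be the sum, over representatives, of $(-X)^{[\Lambda_0:R_0]}1_{\Lambda_0}\otimes1_{\Lambda_\epsilon^*}$, with the coefficients \eqref{eq:Oplus} and divided by the volumes of the stabilizers. For the product of the operators $J_s$ we have
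\[
J_s\phi_s=c_sO^+_\bm(X),\qquad J_s\hat\phi_s=c_s(-qX)^{-t}O^{+\vee}_\bm(X).
\]
Both vanish at $s=0$ by Proposition \ref{prop:FL}, and $\prod\gamma_i=-(-1)^t$. Multiply the congruences \eqref{eq:jet} and compare the coefficients of $s$.
\end{proof}

\part{Special cycles and derived fixed points}

\section{Rapoport--Zink spaces and intersection numbers}\label{sec:RZ}

\subsection{The moduli spaces}
By a \emph{module} we mean a strict formal $O$-module $X$ with $O_F$-action. We use Faltings duality, the relative crystal $\BD(X)=\BD(X)_0\oplus\BD(X)_1$, and relative Grothendieck--Messing theory \cite{Fa,ACZ,LMZ}. Let $\ell(X)$ be the part of $\Lie X$ on which $O_F$ acts through the structure map. It is a quotient of $\BD(X)_0$. Let $\CE$ be the principally polarized module over $\breve O$ of relative height $2$ and dimension $1$ with $\ell(\CE)=0$.

Let $\BX$ be the special fiber of $\bar\CE\times\CE^{n-1}$, where the bar conjugates the action. Give it the product polarization, multiplied by $\varpi$ on $t$ of the factors. The lattice $\Hom_{O_F}(\CE_\BF,\BX)$ has volume $q^{-t-1}$ and spans $\BV$.

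The space $\CN$ \cite{RZ} classifies periodic chains of isogenies $X_{i-1}\to X_i$ of degree $q^{2m_i}$, with a quasi-isogeny of height zero from $X_0$ to $\BX$ modulo $\varpi$. Each $X_i$ has relative height $2n$ and dimension $n$, and $\ell_i=\ell(X_i)$ is a line bundle. The polarization of $\BX$ is required to induce isomorphisms $X_{\epsilon-i}\cong X_i^\vee$.

Put $\BD_i=\BD(X_i)_0$, and let $s_i:\ell_{i-1}\to\ell_i$ be the transition maps. The chain $\BD_\bullet$ is locally a direct sum of $n$ periodic chains, each freely generated by one element \cite[Ch.~3]{RZ}. So it is locally projective among periodic chains, and
\[
\CH^\nu=\Hom(\BD_\bullet,\ell_{\bullet-\nu})\qquad(\nu=0,1)
\]
is a vector bundle of rank $n$. By duality, the Hodge filtration on $\BD(X_\bullet)_1$ is determined by that on $\BD_\bullet$. Hence lifting a point of $\CN$ along a square-zero ideal amounts to lifting the surjection $\BD_\bullet\to\ell_\bullet$. In other words,
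\begin{equation}\label{eq:smooth}
\begin{gathered}
\CN\text{ is formally smooth over the stack of periodic chains of line bundles,}\\
\text{with relative tangent bundle }\CH^0 .
\end{gathered}
\end{equation}
In particular $\CN$ is regular of dimension $n$, with local equation $\prod s_i=\varpi$, as in \cite{Go}.

Let $\CP$ classify two points of $\CN$ with an isomorphism, up to a scalar, between their chains $\ell_\bullet$. By \eqref{eq:smooth} it is formally smooth over each factor, with relative tangent bundle $\CH^0/\CO$. Put $\Gamma_g(x)=(x,gx,\mathrm{id})$. For a vertex lattice with $0<t<n$, \cite{ZZ} blows up the ideal $(s_1(x),s_1(y))$ on $\CN\times\CN$. Our $\CP$ is the open part where each of the two elements generates this ideal. It contains the strict transforms of all graphs, so the two definitions of $\Int$ agree.

Let $I$ be the ideal of $\CZ_i(u)$. The obstruction to lifting $u$ modulo $I^2$ is a section of $\ell_i\otimes I/I^2$, and it generates $I/I^2$. Moreover $I$ is nowhere zero, since the \'etale period map sends the generic fiber of $\CZ_i(u)$ into a hyperplane. So $\CZ_i(u)$ is a Cartier divisor with normal bundle $\ell_i$; compare \cite{KR,Ho19}.

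\subsection{A formula for the intersection number}
Let $R_0$ act on $\BV$ by self-adjoint operators, with $Ru$ a lattice. Let $Z\subset\CZ_0(u)$ be the locus where $R_0$ acts on $X_\bullet$, and acts through the same character on all $\ell_i$. For $R=O_F[g]$ this is the intersection defining $\Int(g,u)$.

On $Z$ we have isogenies $Ru\otimes\CE\to X_i$ of fixed degrees for $0\le i<r$. Their kernels embed $Z$ as a closed subspace in the $\varpi$-adic completion of a projective scheme. There are no points in characteristic zero, since $\ell(\CE)=0$. So $Z$ is a proper scheme over an artinian ring.

We use two standard facts.
\begin{enumerate}
\item[(F1)] Let $\mathcal X\subset\CV$ be a regular immersion with normal bundle $N$ of rank $c$, and let $\CG$ be coherent on $\CV$. Filter $\CG$ by the powers of the ideal of $\mathcal X$. In the Grothendieck group, the derived restriction of $\CG$ to $\mathcal X$ equals that of $\gr\CG$ to the zero section of $N$. Suppose that $\dim\CG\le c$ and that the intersection is a proper scheme $Z$. Then $\chi(\CO_{\mathcal X}\otimes^\BL\CG)$ depends only on the $c$-dimensional cycle of $\CG$. For $\CG=\CO_{\mathcal Y}$ of pure dimension $c$, it is $\deg\{c(N)\cap s(Z,\mathcal Y)\}_0$. See \cite[\S6.1, \S18.3, \S20]{Fu}.
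\item[(F2)] Let $\mathcal Y'\to\mathcal Y$ be formally smooth and compatible with closed immersions of $Z$. Then $c(T_{\mathcal Y'/\mathcal Y})\cap s(Z,\mathcal Y')=s(Z,\mathcal Y)$ \cite[Example 4.2.6]{Fu}.
\end{enumerate}
Both concern only normal cones, and so apply to formal schemes. By (F1),
\begin{equation}\label{eq:segre}
\Int=\deg\{c(\ell_0)\,c(\CH^0)\cap s(Z,\CN)\}_0 .
\end{equation}
Suppose that $Z$ is embedded in a second space $\CN'$, with the same chain $\ell_\bullet$. Apply (F2) to the fiber product of $\CN$ and $\CN'$ over the stack in \eqref{eq:smooth}. This shows that $c(\CH^0)\cap s(Z,\CN)$ \emph{depends only on $Z$ and $\ell_\bullet$}. This is Siebert's argument for virtual classes \cite{Si}.

\subsection{Descent}
For a pair of rank $n$ whose parity is not that of $t$, identify $W(\xi)$ with $\BV$, take $u=1$, and define $\Int_\bm(P,\xi)$ by \eqref{eq:segre}.

\begin{proposition}\label{prop:descent}
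Theorem \ref{thm:main} follows if $\Int_\bm=-\partial O_\bm$ holds for all such pairs, over all fields $F_0$.
\end{proposition}

\begin{proof}
Write $R_0=\prod_jO_j[T]/(P_j)$ and $d_j=[O_j:O]$. On $Z$ the chain $X_\bullet$ decomposes accordingly. The action on $\ell_\bullet$ selects, locally on $Z$, an index $j$ and one of the $d_j$ embeddings $O_j\to\breve O$. The other factors have $\ell=0$. So they are of the form $L'_\bullet\otimes\CE$, for self-dual chains $L'_\bullet$ in the other factors of $\BV$ of the kind counted by $U$.

The degree $d_j$ is odd. Otherwise the $j$-th factor would split into two modules dual to each other, exactly one of which has $\ell\neq0$. For odd $d_j$, the modules that occur are equivalent to strict $O_j$-modules with $O_j\otimes O_F$-action, compatibly with $\ell$ and duality \cite[\S3]{Mi}, \cite[\S1.3]{LMZ}. So $Z$ is a disjoint union of schemes $Z$ for pairs over the $O_j$, with the same line bundles. By the remark after \eqref{eq:segre}, $\Int$ is the corresponding sum of the numbers $d_j\Int(P_j,\xi_j)$.

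On the analytic side, apply the Leibniz rule to the product formula for $G(X,y)$, and apply Proposition \ref{prop:FL} to the undifferentiated factors. The type left for the differentiated factor $j$ has parity opposite to that of $\BV_j$. This is impossible for even $d_j$. For odd $d_j$ the factor contributes $d_j\,\partial O(P_j,\xi_j)$. We obtain the same sum.
\end{proof}

\section{Reduction to the pro-unipotent radicals}\label{sec:radical}

We now prove the geometric counterpart of Lemma \ref{lem:Hall}. Fix a pair, so that $T$ is a self-adjoint quasi-endomorphism of $X_\bullet$.

\subsection{Spaces of extensions}
For $\nu=0,1$, let $\CV^\nu\to\CN$ classify the following data:
\begin{itemize}
\item an extension of periodic chains of modules $0\to X_{\bullet-\nu}\to Y_\bullet\to X_\bullet\to0$;
\item a splitting of it in the isogeny category, such that $\left(\begin{smallmatrix}0&\lambda\\-\lambda&0\end{smallmatrix}\right)$ induces isomorphisms $Y_{\epsilon+\nu-i}\cong Y_i^\vee$, where $\lambda$ is the polarization;
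\item a splitting of the extension of chains $0\to\ell_{\bullet-\nu}\to\ell(Y_\bullet)\to\ell_\bullet\to0$.
\end{itemize}
The first two items define a locally closed subspace of a space of quasi-isogenies, and the third is affine over it. Given a lift of $X_\bullet$, lifting these data amounts to lifting the induced map $\BD(Y_\bullet)_0\to\ell_{\bullet-\nu}$, whose restriction to $\BD_{\bullet-\nu}$ is prescribed. So $\CV^\nu\to\CN$ is formally smooth with relative tangent bundle $\CH^\nu$. In particular $\CV^\nu$ is regular.

Let $\CN^0=\CN\times\mathbb A^1$ classify scalar endomorphisms of $\ell_\bullet$, and let $\CN^1$ classify maps of chains $b:\ell_\bullet\to\ell_{\bullet-1}$. The space $\CN^1$ is given by the equations $s_1b_1=\dots=s_rb_r$. So both spaces are flat of pure dimension $n+1$. Embed $\CN^\nu$ in $\CV^\nu$ by taking the trivial extension and changing the last splitting by $b$. Define a section $\sigma_T:\CN\to\CV^\nu$ by changing the first splitting by $-T$ instead.

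These two subspaces meet where $T$ lifts to a homomorphism $X_\bullet\to X_{\bullet-\nu}$ inducing $b$. By (F1) and (F2), $\Int_\bm=\chi(\CO_{\sigma_T\CZ_0(u)}\otimes^\BL\CO_{\CN^0})$. Define
\begin{equation}\label{eq:Intplus}
\Int^+_\bm=\chi(\CO_{\sigma_T\CZ_0(u)}\otimes^\BL\CO_{\CN^1})=\deg\{c(\ell_0)\,c(\CH^1)\cap s(Z^+,\CN^1)\}_0,
\end{equation}
where $Z^+\subseteq Z$ is the locus where $T$ lowers the chain.

Pushout gives a map $\CV^1\to\CV^0$ compatible with $\sigma_T$. It is \'etale on generic fibers, where $\CH^1\cong\CH^0$. Let $\CS$ be the inverse image of $\CN^0$. On $\CS$, the module $Y_i$ is the quotient of $X_{i-1}^2$ by the graph of an endomorphism $\bar T_i$ of $G_i=\ker(X_{i-1}\to X_i)$. The family $\bar T=(\bar T_i)$ is self-adjoint. In particular $\CS$ is of finite type over $\CN$.

\begin{lemma}\label{lem:dim}
The special fiber of $\CS$ has dimension at most $n$.
\end{lemma}

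\begin{proof}
Work over the spectrum of a completed local ring of $\CN$. Let $B_I$ be the stratum where $s_i=0$ exactly for $i\in I\neq\emptyset$. It is regular, and its closure has dimension $n-|I|$.

At a geometric point of $\CS$ over $B_I$, let $c$ be the coordinate in $\mathbb A^1$. In the given splitting, the maps $\ell_{i-1}^2\to\ell(Y_i)\to\ell_i^2$ are $\left(\begin{smallmatrix}1&-c\\0&s_i\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}s_i&c\\0&1\end{smallmatrix}\right)$. So for $i\in I$, the endomorphism $\bar T_i$ acts by $c$ on both the kernel and the cokernel of $s_i$. Given $\bar T$, two splittings differ by a map $b$ with all $s_ib_i=0$. These maps form a space of dimension $|I|$. It remains to show that the locus where the possible $\bar T$ form a group of dimension at least $d$ has codimension at least $d$ in $B_I$.

We use the zip attached to the stratum, as in \cite{SYZ}. Put $M=\bigoplus_i\operatorname{coker}(\BD_{i-1}\to\BD_i)$. This graded bundle has the quotient $M''=\bigoplus_{i\in I}\ell_i$, with kernel $M'$. The polarization identifies $M^\vee$ with $\bigoplus_i\ker(\BD(X_{i-1})_1\to\BD(X_i)_1)$. The invertible $s_i$ identify $\bigoplus_{i\in I}\ell_{i-1}$ with $M''$. Frobenius and Verschiebung then give an exact sequence
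\[
0\to M''^{(q)}\to M^\vee\to M'^{(q)}\to0,
\]
which is graded up to a fixed permutation of the degrees.

Such data are classified by the stack of a zip datum for $\prod\GL_{m_i}$ whose isogeny is a Frobenius. This stack is smooth of dimension zero and has finitely many points \cite[\S7]{PWZ}. So the codimension of a point is the dimension of its automorphism group.

In a first order deformation of such a datum, the Frobenius twists are constant. Hence every such deformation is obtained by moving $M'$ and keeping the exact sequence fixed. All of them come from deformations of $X_\bullet$ with $\ell_\bullet$ constant, by \eqref{eq:smooth}. Therefore the map from $B_I$ to the stack is flat, and it preserves codimension.

Finally, $\bar T$ is determined by its action on $M$, and it respects the exact sequence by the second paragraph. Fix $\theta\in\BF_{q^2}-\BF_q$. The Cayley transform $(1+\theta\bar T)(1+\bar\theta\bar T)^{-1}$ embeds a neighborhood of $\bar T=0$ in the automorphism group. This gives the required bound.
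\end{proof}

\begin{proposition}\label{prop:linear}
We have $\Int_\bm=\sum_{\bm'}(-1)^{\rho(\bm')}\kappa_{\bm'}\Int^+_{\bm'}$, the sum being over the refinements of $\bm$.
\end{proposition}

\begin{proof}
We write each term as $\chi(\CO_{\sigma_T\CZ_0(u)}\otimes^\BL\CG)$, for a bounded coherent complex $\CG$ on $\CV^1$ supported on $\CS$. For $\Int_\bm$, take the derived pullback of $\CO_{\CN^0}$.

For a refinement, let $\pi:\CN'\to\CN$ be the projection. It is proper, and finite \'etale on generic fibers. Each step of the finer chain lies inside one step $X_{i-1}\to X_i$. Pulling back and pushing out $Y_i$ defines a map $\pi^*\CV^1\to\CV'^1$. This map is compatible with $\sigma_T$ and is \'etale on generic fibers. Pull back $\CO_{\CN'^1}$ along it, and apply $R\pi_*$. By the projection formula, the resulting complex computes $\Int_{\bm'}^+$.

By Lemma \ref{lem:dim}, $\dim\CS\le n+1$, and every component of dimension $n+1$ meets the generic fiber. By (F1), it suffices to compare multiplicities along the components which meet $\sigma_T\CZ_0(u)$. On a component, a power of $\bar T$ is idempotent, and its image has constant order. Since $T$ is topologically nilpotent, $\bar T$ is nilpotent on the components in question. There the first complex has multiplicity one. The multiplicity of the second is the number of refinements of type $\bm'$ of the chain of Tate modules which are lowered by $\bar T$. Now apply Lemma \ref{lem:Hall}.
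\end{proof}

\section{Moves which change the rank}\label{sec:moves}

For rational $\sigma>0$, let $w_\sigma$ be the Gauss valuation on the fraction field of $O[[T]]$ with $w_\sigma(\varpi)=1$ and $w_\sigma(T)=\sigma$. The \emph{slopes} of $P$ are the valuations of its roots. We consider three moves on pairs of rank $N$.
\begin{enumerate}
\item[(M1)] Multiply $A$ by a unit of $O[T]/(P)$.
\item[(M2)] Suppose that $A\in O[T]$, $C\in(\varpi,T^\delta)O[[T]]$, and $P+CA$ is a unit times a distinguished polynomial $P'$ of degree $N$. Replace $(P,A)$ by $(P',A)$.
\item[(M3)] Suppose that $\varpi A\in O[T]$, and let $\chi$ be distinguished of degree $\delta$. Replace $(P,A)$ by $(\chi P+\varpi^2A,\,P)$, which has rank $N+\delta$.
\end{enumerate}
They preserve the parity. Let $\mathbf e$ be the type with jumps $0$ for $1\le i\le\epsilon$ and $1$ for $\epsilon<i\le r$.

We need one more counting function. Let $\ba$ be any type, not necessarily symmetric. Let $\Phi_\ba$ count the chains of $O_F$-lattices of type $\ba$ in $W(\xi)$ with
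\[
TL_i\subseteq L_{i-1},\qquad L_\epsilon=L_0^\vee,\qquad 1\in L_0 .
\]
Extend $\Int^+_\bm$ and $\partial O_\bm^+$ by zero from the pairs whose parity is not that of $t$. All these functions are zero if the type has a negative entry.

\begin{proposition}\label{prop:moves}
Let $\Psi$ be one of $\Int^+$, $\partial O^+$ and $\Phi$.
\begin{enumerate}
\item $\Psi_\bm$ and $\Psi_\bm^\vee$ are locally constant and invariant under \textup{(M1)}, and $\Psi_\bm$ is invariant under \textup{(M2)}.
\item If \textup{(M3)} takes $x$ to $x'$, then $\Psi^\vee_\bm(x)=\Psi_{\bm+\mathbf e}(x')$.
\item On the support of $\Psi_\bm^\vee$ we have $\varpi A\in O[T]$. On the support of $\Psi_\bm$ we have $A\in O[T]$ and $T^\delta A\in(\varpi,T^N)$. On both, $m\,w_{1/m}(P)$ is at least the sum of any $m$ or fewer of the jumps, for each $m\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The finite module.} Put $\fc_i=\{f\in O[[T]][1/\varpi]:r\,w_{1/r}(f)\geq-i\}$. Let $j=0$ for $\Psi$ and $j=\epsilon$ for $\Psi^\vee$. A chain lowered by $T$ exists only if $P\in\fc_{-N}$. In that case, let $\BL_\bullet$ be the smallest such chain in $E_0$ with $1\in\BL_j$, and put $\BL_i^\sharp=(\BL_{\epsilon-i})^\vee$. Using the basis $1,\dots,T^{N-1}$, we find modulo $P$ that
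\[
\BL_i=\fc_{i-j},\qquad \BL^\sharp_i=A^{-1}\fc_{i+j+\delta-N}.
\]
All chains which we count lie between $\BL_\bullet$ and $\BL^\sharp_\bullet$, after tensoring with $O_F$ where needed. Likewise, on $Z^+$ there are isogenies $\BL_i\otimes\CE\to X_i\to\BL_i^\sharp\otimes\CE$. So our functions vanish unless $P\in\fc_{-N}$ and $A\in\fc_{2j+\delta-N}$. These conditions are preserved in both directions by the moves, and they imply the statements on $A$ in (3). When they hold, put
\[
Q_i=\BL^\sharp_i/\BL_i\cong\fc_{i+j+\delta-N}/(P\fc_{i+j+\delta}+A\fc_{i-j}).
\]
This is a finite cyclic graded module over $\bigoplus_{i\in\BZ/r}\fc_i$. By the last formula, it is unchanged by small perturbations of the pair and by the three moves. It carries a perfect symmetric pairing $Q_i\times Q_{\epsilon-i}\to F_0/O$. Two such pairings differ by a unit of degree zero, and this unit is a norm. So $Q\otimes O_F$ is unchanged up to isometry.

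The chain $\BL_\bullet$ is freely generated by $N$ elements, of degrees $j,j-1,\dots,j-N+1$. Hence (M3) adds $\mathbf e$ to its type, and the other moves do not change its type.

\emph{Counting functions.} The chains we count correspond to graded submodules of $Q$ or $Q\otimes O_F$. This proves (1) and (2) for $\Phi$, and (1) for $\partial O^+$. Under (M3), the exponent of $-X$ increases by $N-t$. Indeed, the new $R_0$ and the new $\Lambda_0$ are obtained from $\varpi R_0$ and $\Lambda_0$ by adding the same unimodular summand, spanned by $1,\dots,T^{\delta-1}$. The sign in the last expression of \eqref{eq:Oplus} also changes by $(-1)^{N-t}$. So $O^+$ changes by a power of $X$. As $O^+(1)=0$, this proves (2).

\emph{Intersection numbers.} Let two pairs have isometric modules $Q\otimes O_F$, and mark the objects of the second by a prime. On $Z^+$ we have $X_\bullet=(\BL_\bullet\otimes\CE)/H_\bullet$. Here $H_\bullet$ is a self-orthogonal finite locally free graded submodule of $\ker(\BL_\bullet\otimes\CE\to\BL_\bullet^\sharp\otimes\CE)$. This kernel and its duality depend only on $Q\otimes O_F$. Put $X'_\bullet=(\BL'_\bullet\otimes\CE)/H_\bullet$.

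Lift the isometry to a map of $O_F$-chains $\BL^\sharp\to\BL'^\sharp$. The sequence $0\to\BL\to\BL^\sharp\oplus\BL'\to\BL'^\sharp\to0$ is split exact. Hence so is
\[
0\to\BL_\bullet\otimes\CE\to X_\bullet\times(\BL'_\bullet\otimes\CE)\to X'_\bullet\to0 .
\]
So $X'_\bullet$ is strict and has the same chain $\ell_\bullet$. The map $X_\bullet\to X'_\bullet$ commutes with $T$ up to a map through $\BL'\otimes\CE$, so $b$ is also the same. The construction is reversible, and therefore $Z^+\cong Z'^+$.

As after \eqref{eq:segre}, the class $c(\CH^0)\cap s(Z^+,\CN^1)$ depends only on $(Z^+,\ell_\bullet,b)$. By \eqref{eq:Intplus}, it remains to compare the classes $\ell_j+\CH^1-\CH^0$ in $K^0(Z^+)$. The class $\CH^1-\CH^0$ is additive in the chain $\BD_\bullet$, and for $\BL_\bullet\otimes\CE$ it telescopes to $\ell_{j-N}-\ell_j$. The split sequence now gives the equality, because $j-N$ modulo $r$ is unchanged by the moves.

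\emph{The bound on $P$.} On the support, there is a chain of the given type lowered by $T$, over $O$, $O_F$ or $\breve O$. For $\Int^+$, take Dieudonn\'e modules. Let $\kappa$ be the Jordan type of $T$ on one member modulo $\varpi$. This member is presented over the power series ring by a matrix congruent to $\mathrm{diag}(T^{\kappa_i})$ modulo $\varpi$, with determinant $P$ up to a unit. So $m\,w_{1/m}(P)\geq\sum\min(\kappa_i,m)=\dim\ker T^m$. For an operator lowering a flag, $\dim\ker T^m$ is at least the sum of any $m$ jumps.
\end{proof}

\section{Fourier transforms of Kudla--Rapoport divisors}\label{sec:Fgeo}

Put $\sq=q^2$. Let $B$ be the ring of integers in a finite extension of $\breve O[1/\varpi]$, with $v(\varpi)=1$, or let $B=\BF[[z]]$, with $v(z)=1$. Let $X$ be a module of signature $(1,n-1)$ over $B$, with a quasi-isogeny from its special fiber to $\BX$. For $u\in\BV$, let $\si_X(u)$ and $\si_X^\vee(u)$ be the valuations of the ideals on which $u$ lifts to $X$ and to $X^\vee$.

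\subsection{Breuil windows}
Write $B$ as a quotient of $\mathfrak S=W(\BF)[[z]]$, sending $z$ to a uniformizer, and let $\sigma(z)=z^p$. We use the following theorem of Lau \cite[Theorems A, B and 6.6]{Lau}, valid for all $p$. For $1\le a\le\infty$, the $p$-divisible groups over $B/z^a$ are equivalent, compatibly in $a$, to free $\mathfrak S/z^a$-modules $\mathfrak M$ with a map $\mathfrak M\to\sigma^*\mathfrak M$ whose cokernel is free over $B/z^a$. The cokernel is the Lie algebra. The equivalence is compatible with Dieudonn\'e crystals, and with Tate modules \cite{Lau2}.

Let $q=p^f$. Decompose $\Hom_{O_F\otimes\mathfrak S}(\mathfrak M(\CE),\mathfrak M(X))=\bigoplus_{j\in\BZ/2f}H_j$, with $H_0$ free of rank $n$ over $\mathfrak A=\breve O[[z]]$. The Frobenius $\mathsf f$ of this module identifies $\sigma^*H_{j-1}$ with $H_j$ for $j\ne0,f$. By the signature condition, $\mathsf f(\sigma^*H_{-1})\supset H_0$ has quotient $\ell(X)$, and $\mathsf f(\sigma^*H_{f-1})\subset H_f$ has quotient $B$.

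Let $\tau=\mathsf f^{2f}$, which is semilinear for $\varphi=\sigma^{2f}$. Let $M_0=H_0$, and let $M_1$ be the span of $\mathsf f^fH_f$. Then
\[
M_0\subset M_1\supset\tau M_0,\qquad M_1/M_0=\ell(X)\cong\mathfrak A/\zeta,\qquad M_1/\tau M_0\cong\mathfrak A/\zeta' .
\]
In characteristic $p$ we have $\zeta=\zeta'=\varpi$. In characteristic zero, the reductions of $\zeta$ and $\zeta'$ modulo $\varpi$ have valuations $1$ and $q$.

Let $\mathbf C$ be a completed algebraic closure of $\BF((z))$, and let $\bA=W_{O_F}(O_{\mathbf C})\supset\mathfrak A$. Let $\bP^0$ be the $z$-adic completion of $\bA[1/\varpi]/\bA$, and put $\bP=\bP^0[1/z]$. For a free $\bA$-module $M$, put $\bP(M)=M\otimes\bP$. It has the valuation $v(w)=\max\{v(c):w\in[c]M\otimes\bP^0\}$.

Each $u\in\BV$ lifts uniquely to a $\tau$-invariant power series in $z$ with coefficients in $\breve O[1/\varpi]$. It lifts to a homomorphism modulo $z^a$ exactly when all its $\mathsf f$-translates are integral modulo $z^a$. It suffices to check this in $H_0$. A lift to $X^\vee$ is a lift of $u^*=(\cdot,u)$ to $\Hom(X,\CE)$, and there it suffices to check in $H_f^*$. Hence
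\begin{equation}\label{eq:mult}
\si_X(u)=v\bigl(u\in\bP(M_0)\bigr),\qquad \si_X^\vee(u)=q^{-1}v\bigl(u^*\in\bP(M_1^*)\bigr).
\end{equation}

\subsection{Ladders}
Call an inclusion $M\subset M'$ of free $\bA$-modules \emph{simple} if its determinant is a unit times $\varpi$, plus $[c]$ with $v(c)>0$. We allow $c=0$. In suitable bases the inclusion is $\mathrm{diag}(\zeta,1,\dots,1)$, and $\bA/\zeta$ is a valuation ring. Modulo any power of $z$, multiplication by $\zeta$ on $\bP^0$ is surjective with kernel $\bA/\zeta$. Therefore $\bP(M)\to\bP(M')$ is surjective, it induces the quotient valuation, and its kernel is the line $(M'/M)[1/z]$.

A \emph{ladder} is a sequence $M_k$, extending $M_0$ and $M_1$, with simple inclusions $M_k\subset M_{k+1}\supset\tau M_k$. An \emph{invariant} is a sequence $w_k\in\bP(M_k)$ compatible both with the inclusions and with $\tau$. Put $\si_k(w)=v(w_k)$. Then $\si_k\geq\sq\,\si_{k-1}$. Each $u\in\BV$ is an invariant. Put also $\si^*_k(u)=v(u^*\in\bP(M_k^*))$.

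Let $d_k$ be the largest $v(c)$ such that $\tau M_k\subseteq M_k$ modulo $[c]$. Let $\bar M_k\subset\BV\otimes\breve O$ be the reduction of $M_k$. We have $d_k>0$ exactly when $\bar M_k$ is $\tau$-stable. In that case $\bar M_k$ comes from a lattice $\BL_k\subset\BV$. If $X=X_0$ comes from a point of $\CN$, then $\vol\BL_k=q^{2k-1-t}$.

\begin{lemma}\label{lem:ladder}
Suppose that $M_{k\pm1}$ are defined and $d_k<\infty$. If $\si_k(w)>0$, then $\si_k(w)=\sq\,\si_{k-1}(w)+d_k$. On $\BV$ we have
\[
\si_k=\sq\,\si_{k-1}+d_k1_{\BL_k},\qquad \si^*_k=\si^*_{k+1}+d_k1_{\BL_k^\vee}.
\]
\end{lemma}

\begin{proof}
Write $w_{k-1}=y+y'$, with $y$ in the line $(M_k/M_{k-1})[1/z]$ and $v(y')=\si_k(w)$. Then $w_k=\tau y+\tau y'$. We have $v(\tau y)=\sq v(y)+d_k$ and $v(\tau y')\ge\sq\,\si_k(w)$. So $\si_k(w)=\sq v(y)+d_k$. Also $v(y)=\si_{k-1}(w)$, because $\si_{k-1}\le\sq^{-1}\si_k$.

For $u\in\BV$ we have $\si_k(u)\ge0$, with strict inequality exactly when $u\in\bar M_k$. This gives the first displayed formula. The second is the first for the ladder $\tau^k(M_{-k}^*)$, whose numbers $d$ are $\sq^kd_{-k}$.
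\end{proof}

\subsection{Vertical curves}

\begin{theorem}\label{thm:curves}
Let $C\to\CN$ be a map from a smooth projective connected curve over $\BF$. Let $\si_C(u)$ and $\si_C^\vee(u)$ be the degrees of $\CO(\CZ_0(u))$ and $\CO(\CZ_\epsilon(u))$ on $C$. They extend to Schwartz functions on $\BV$, and $\si_C+q^{-t}\CF\si_C^\vee=0$.
\end{theorem}

\begin{proof}
Dieudonn\'e theory gives lattices $M_0\subset M_1\supset\tau M_0$ over the Witt vectors of the perfection of $C$. At the generic point put $M_{k+1}=M_k+\tau M_k$ for $k\geq1$, and $M_{k-1}=M_k\cap\tau^{-1}M_k$ for $k\le0$. Each step has length one, until we reach $\tau$-stable lattices $M_b$ and $M_a$ \cite[Proposition 2.17]{RZ}. These come from lattices $\BL_a\subsetneq\BL_b$ in $\BV$. The vectors which lift to $X_0$ on all of $C$ form $\BL_a$, and those which lift to $X_0^\vee$ form $\BL_b^\vee$.

Each step is a line or a hyperplane in a vector bundle, so it extends over the curve. We obtain a ladder at each closed point $x$. Let $c_k$ be the degree of the line bundle $M_{k+1}/M_k$. For $a<k<b$, the map $\tau:\varphi^*(M_k/M_{k-1})\to M_{k+1}/M_k$ vanishes to order $d_{k,x}$ at $x$. Hence $\sum_xd_{k,x}=c_k-\sq c_{k-1}$. For $a\le l<b$ put
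\[
S_l=\sq^{-a}c_a1_{\BL_a}+\sum_x\sum_{a<k\le l}\sq^{-k}d_{k,x}1_{\BL_{k,x}} .
\]
On $\BL_a$ this telescopes to $\sq^{-l}c_l$. Off $\BL_a$ it equals $\sq^{-l}\sum_x\si_{l,x}$, by Lemma \ref{lem:ladder}. By \eqref{eq:mult}, and since $\CZ_0(u)$ has normal bundle $\ell_0$, we get $\si_C=S_0$. A vector of $\BL_b-\BL_a$ is a nonzero section of $M_b/M_{b-1}$, so $S_{b-1}=\sq^{1-b}c_{b-1}1_{\BL_b}$.

Similarly, $\si_C^\vee$ differs from $q^{-1}\sum_x\sum_{1\le k<b}d_{k,x}1_{\BL^\vee_{k,x}}$ by a multiple of $1_{\BL_b^\vee}$. So $S=\si_C+q^{-t}\CF\si_C^\vee$ differs from $S_{b-1}$ by a multiple of $1_{\BL_b}$. Thus $\CF S$ is a multiple of $1_{\BL_b^\vee}$. Now exchange $X_0$ and $X_0^\vee$. The same argument shows that $\CF S$ is a multiple of the characteristic function of a lattice strictly containing $\BL_b^\vee$. Hence $S=0$.
\end{proof}

\subsection{CM points}
Let $T$ act on $W=\BV$ as in \S\ref{sec:Fan}. Suppose that $B$ has characteristic zero and that $E$ acts on $X$ up to isogeny. Then $E$ acts on $\ell(X)$ through an $F$-embedding $\iota$ of one of its fields. Suppose also that the polarization lifts up to isogeny. By duality, this field is $E_i$ for an inert $i$, and $\iota$ determines the CM type of $X$.

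Conversely, let $\iota$ be an $F$-embedding of an inert $E_i$. By local CM theory \cite[\S3.7]{CCO}, there is exactly one isogeny class of lifts of $\BX$ with this CM type. The polarization lifts, because $X^\vee$ has the same CM type. The members of the class correspond to the lattices $\Lambda=\Hom_{O_F}(T_p\CE,T_pX)$ in a hermitian space $V_\iota$. The factors away from $i$ have $\ell=0$. So $V_\iota=V'\oplus W'$, where $W'=\prod_{j\ne i}W_j$ and $V'$ is an $E_i$-line.

\begin{theorem}\label{thm:CM}
We have $V_\iota\cong W^{(i)}$. If $\Lambda$ has volume $q^{-t}$, then $\si_X+q^{-t}\CF\si_X^\vee=e_i^{-1}\sK_i1_\Lambda$.
\end{theorem}

\begin{proof}
\emph{Step 1: the ladder.} For $k\geq1$, let $M_{k+1}$ be the reflexive hull of $M_k+\tau M_k$. For $k\le0$, put $M_{k-1}=M_k\cap\tau^{-1}M_k$. These modules are defined over two-dimensional regular local rings $\breve O[[z^{1/p^j}]]$, so they are free. The elements $\varphi^k\zeta$ and $\zeta'$ are coprime. Hence we get an infinite ladder with $M_{k+1}/M_k\cong\bA/\varphi^k\zeta$, and all $d_k$ are finite.

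Among any $n$ consecutive $d_k$ one is positive \cite[Proposition 2.17]{RZ}. A positive $d_k$ is at least $\min(1,\sq^k)v(z)$. So we may iterate Lemma \ref{lem:ladder} to get
\[
\si_X=\sum_{k\le0}\sq^{-k}d_k1_{\BL_k},\qquad \si_X^\vee=q^{-1}\sum_{k\geq1}d_k1_{\BL_k^\vee}.
\]
Moreover $\vol\BL_k=q^{2k-1}\vol\Lambda$. This holds when the framing has height zero, and it is preserved by isogenies.

For an invariant $w$, put $\mu_\Lambda(w)=\lim_{k\to\infty}\sq^{-k}\si_k(w)$. This is an increasing limit. On $\BV$ it equals $\sum_{k\in\BZ}\sq^{-k}d_k1_{\BL_k}$, which is the left side of the theorem.

The lattice $\Lambda$ is the set of $\tau$-invariants in $M_k\otimes W_{O_F}(\mathbf C)$. So the vectors of $V_\iota/\Lambda$ are also invariants of the ladder. We prove, for all lattices $\Lambda$, all $u\in W_i$ and all $\lambda\in V_\iota$, that
\begin{equation}\label{eq:mu}
\mu_\Lambda(u+\lambda)=\frac{1}{e_i(1-q_i^{-2})}\int_{y\in V',\ \lambda-y\in\Lambda}\frac{dy}{\max(\|u\|,\|y\|)} .
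\end{equation}
The case $\lambda\in W'$ is the theorem. We enlarge $B$ whenever necessary.

\emph{Step 2: maximal orders.} Suppose that $\Lambda$ is the sum of an $O_{E_i}$-lattice in $V'$ and a lattice $\Lambda'\subset W'$. The ladder of the second summand is constant. On it $\si_k$ is $\infty$ on $\Lambda'$ and $0$ elsewhere. So we may assume that $E=E_i$. Put $e=e_i$, and let $\pi$ be a uniformizer of $E_{0}$.

The $M_k$ are free of rank one over $O_E\otimes_{O_F}\bA$, which is a product of $f_i$ local rings. We have $M_k=\varphi^k(\beta)M_{k+1}$ and $\tau M_k=\beta'M_{k+1}$. Each of $\beta,\beta'$ is a unit in all factors but one. In that factor it is a unit times $\pi$, plus $[c]$, where $v(c)=1/e$ for $\beta$ and $v(c)=q/e$ for $\beta'$.

The number $d_k$ is the valuation of $\beta'$ modulo $\varphi^k\beta$. So it is $\min(\sq^k,q)/e$ for $k$ in one class modulo $f_i$, and zero otherwise. The $\BL_k$ therefore run through all $O_E$-lattices in $W$. Their volumes are odd powers of $q$ times $\vol\Lambda$, so $V'\cong V_i$. Comparing with \eqref{eq:K} gives \eqref{eq:mu} for $\lambda\in\Lambda$.

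Choose a generator $m$ of $M_0$, and normalize $\beta'$ by $\tau m=(\beta'/\beta)m$. Choose units $\omega,\omega'$ of $O_E\otimes W_{O_F}(\mathbf C)$ with $\varphi\omega=\beta\omega$ and $\varphi\omega'=\beta'\omega'$. Then $\lambda_0=(\omega/\omega')m$ generates $\Lambda$, and it equals $\varphi^k(\omega)/\omega'$ times a generator of $M_k$. The factor $\omega'$ changes valuations on the $\pi^j$-torsion of $\bP$ by a bounded amount. So $\mu_\Lambda(\pi^{-j}\lambda_0)=\nu_j$, where $\nu_j=v(\pi^{-j}\omega)$.

This valuation is attained in the factor where $\beta$ is not a unit. There $\varphi^{f_i}\omega$ is a unit times $\beta\omega$. Hence the minimum of $q_i^2\nu_j$, $\nu_{j-1}$ and $\nu_j+1/e$ is attained twice, with $\nu_0=\infty$. This forces $\nu_j=q_i^{-2j}/(e(1-q_i^{-2}))$ for $j\geq1$. None of these numbers is a value of $\mu_\Lambda$ on $W$. So $\mu_\Lambda(u+\lambda)=\min(\mu_\Lambda(u),\mu_\Lambda(\lambda))$, which is \eqref{eq:mu}.

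\emph{Step 3: isogenies.} Every lattice contains one as in Step 2. In particular $\si_k(w)\geq0$ for large $k$, for every $w=u+\lambda$. Assume \eqref{eq:mu}, and let $\Lambda^\dagger=\Lambda+O_F\lambda$ have index $\sq$ over $\Lambda$. It suffices to show, for $w\notin\Lambda^\dagger$, that
\begin{equation}\label{eq:add}
\mu_{\Lambda^\dagger}(w)=\sum_{c\in\BF_\sq}\mu_\Lambda(w-c\lambda).
\end{equation}
The terms on the right, and $\mu_\Lambda(\lambda)$, are finite by \eqref{eq:mu}.

The inclusion $M_k\subset M^\dagger_k$ is simple with determinant $\varpi$. The kernel on $\bP$ is the line spanned by $\lambda_k$. Take $k$ large, and write $w_k=[a]\lambda_k+y$ with $v(y)=\si^\dagger_k(w)$. Comparing with $\tau w_k$ gives
\begin{equation}\label{eq:AS}
[a^\sq-a]\lambda_{k+1}=y-\tau y\quad\text{in }\bP(M_{k+1}).
\end{equation}

Suppose first that $\mu_\Lambda(\lambda)=0$. If $v(y)>0$, then \eqref{eq:AS} gives $c\in\BF_\sq$ with $v(a-c)\geq v(y)$. So $\si^\dagger_k(w)=\max_c\si_k(w-c\lambda)$, and at most one of these terms is positive. This gives \eqref{eq:add}.

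Suppose next that $\mu_\Lambda(\lambda)>0=\mu_\Lambda(w)$. If $v(y)>0$, then $v(a)=-\si_k(\lambda)$, and so $\si_{k+1}(w)>0$. This is false, so both sides of \eqref{eq:add} vanish.

In the remaining case $\si_k(\lambda)$ and all $\si_k(w-c\lambda)$ are positive. Up to an error of larger valuation, $\lambda_k$ spans the kernel of $\bP(M_k)\to\bP(M_{k+1})$. Since $y$ realizes the quotient valuation modulo $\lambda_k$, its image in $\bP(M_{k+1})$ still has valuation $v(y)$. By \eqref{eq:AS} and Lemma \ref{lem:ladder},
\[
v(y)=v(a^\sq-a)+\si_{k+1}(\lambda)=\sum_cv([a-c]\lambda_k)+d_{k+1}.
\]
Each summand is positive and finite, hence less than $v(y)$, hence equal to $\si_k(w-c\lambda)$. Finally $\sq^{-k}d_{k+1}\to0$, because $\mu_\Lambda(\lambda)$ is finite. This proves \eqref{eq:add}.
\end{proof}

\subsection{The dual relation}

\begin{theorem}\label{thm:dual}
Put $\Delta_\bm=\Int_\bm^++\partial O^+_\bm$. For separable $P$, the functions $\Delta_\bm$ and $\Delta_\bm^\vee$ are locally integrable on $W$, and $\Delta^\vee_\bm=-q^t\CF\Delta_\bm$.
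\end{theorem}

\begin{proof}
Let $Y\subset\CN$ be the locus where $T$ lowers the chain. We decompose the class of $\BL\sigma_T^*\CO_{\CN^1}$, which is supported on $Y$.

Let $\Gamma\subset E^1$ be a discrete cocompact free subgroup lying in the split factors. For $x\in Y(\BF)$, the lattice of homomorphisms $\CE\to X_0$ is $T$-stable and integral. It has bounded index in its dual, by \cite[Proposition 2.17]{RZ}. Such lattices form finitely many $\Gamma$-orbits, and each of them confines $x$ to a projective subscheme. After shrinking $\Gamma$, the quotient $Y/\Gamma$ is therefore a noetherian formal scheme with proper reduced locus.

Next, $Y$ is $\varpi$-adic. To see this, consider a point over $\BF[[z]]$. The reflexive hull of $O_EM_0$ is free of rank one over $O_E\otimes\mathfrak A$. On a generator, $\tau$ is a constant times an integral unit congruent to $1$ modulo $z$. Hence the $\tau$-invariant series have bounded denominators. By \eqref{eq:mult}, a multiple of a generator $u$ of $W$ lifts over $\BF[[z]]$. So the point factors through the scheme $Z^+$ for this multiple, and thus through $\CN_{\mathrm{red}}$.

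On the generic fiber the intersection defining $Y$ is transversal, since $T$ has distinct eigenvalues. Apply (F1) to the regular immersion $\sigma_T$. The normal cone of $Y$ in $\CN^1$ has dimension at most $n+1$, and it lies in the bundle $\CH^1$ of rank $n$. Modulo $\varpi$-torsion, it is the whole bundle over the flat part of $Y$. The torsion is filtered by sheaves on $\CH^1|_{Y_{\mathrm{red}}}$. By \cite[Proposition 1.9 and Example 15.1.5]{Fu}, applied over $Y_{\mathrm{red}}/\Gamma$, their classes are pullbacks of classes of curves and points. It follows that
\[
\Int_\bm^+=\sum_x\si_{X_0(x)}+\sum_Cn_C\,\si_C,
\]
and the same formula holds with $\vee$. Here $x$ runs over the geometric points of the generic fiber of $Y$, $C$ runs over proper curves, and each sum has finitely many $\Gamma$-orbits.

For inert $i$ there are $e_if_i$ embeddings $\iota$. The points $x$ with given $\iota$ correspond to the self-dual chains of type $\bm$ in $W^{(i)}$ which are lowered by $T$. The sums over $\Gamma$ converge in $L^1_{\mathrm{loc}}$, since $\sum_{\gamma\in\Gamma}\vol(\gamma L\cap L')$ is finite for lattices $L,L'$ in the split factors. Theorems \ref{thm:curves} and \ref{thm:CM} now give
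\[
\Int_\bm^++q^{-t}\CF\Int^{+\vee}_\bm=\sum_{i\ \mathrm{inert}}f_i\,\sK_i\bigl(U^+_\bm|_{W^{(i)}}\bigr).
\]
Add Proposition \ref{prop:Fan}.
\end{proof}

\part{The proof of the arithmetic transfer identities}

\section{An uncertainty principle in growing rank}\label{sec:unc}

For partitions $\nu$ and $\nu'$, let $\Phi_{\nu,\nu'}$ be the function $\Phi_\ba$ whose jumps between $L_0$ and $L_0^\vee$ are the column lengths of $\nu$, and whose other jumps are those of $\nu'$. We pad with zeros as needed. This function lives in rank $|\nu|+|\nu'|$, on pairs with the parity of $|\nu|$. On $W$ it is a sum of functions $1_L$, for vertex lattices $L$ of type $|\nu|$. Hence
\begin{equation}\label{eq:Phi}
q^{|\nu|}\CF\Phi_{\nu,\nu'}(P,A)=\Phi^\vee_{\nu,\nu'}(P,A)=\Phi_{\nu',\nu}(P,\varpi A).
\end{equation}

\begin{lemma}\label{lem:indep}
The functions $\Phi_{\nu,\nu'}$ are linearly independent.
\end{lemma}

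\begin{proof}
Take a nontrivial relation of minimal rank. The rank is positive. By \eqref{eq:Phi} we may assume that some $\nu'$ occurring in it is nonempty. Let $\delta$ be the largest part of any such $\nu'$. Pull the relation back along (M3), and apply $\CF$. By Proposition \ref{prop:moves}, this removes one part $\delta$ from each $\nu'$ that has one, and kills the other terms. We obtain a nontrivial relation of lower rank.
\end{proof}

\begin{theorem}\label{thm:unc}
Fix $\delta\geq1$, $t\geq0$, and a class of ranks modulo $\delta$. Let $\Delta$ and $\Delta^\vee$ be locally constant \textup{(M1)}-invariant functions on the pairs of all ranks $N$ in this class. Assume the following.
\begin{enumerate}
\item[(i)] \textup{(Support.)} On the support of $\Delta^\vee$ we have $\varpi A\in O[T]$. On that of $\Delta$ we have $A\in O[T]$ and $T^\delta A\in(\varpi,T^N)$. On both, $N-\delta w_{1/\delta}(P)\le t$.
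\item[(ii)] \textup{(Dual relation.)} For separable $P$ and each $W$, the functions are locally integrable and $\Delta^\vee=\CF\Delta$.
\item[(iii)] \textup{(Moves.)} $\Delta$ is invariant under \textup{(M2)}, and $\Delta^\vee(x)=\Delta(x')$ whenever \textup{(M3)} takes $x$ to $x'$.
\end{enumerate}
Then in each rank, $\Delta$ is a linear combination of the $\Phi_{\nu,\nu'}$ with $|\nu|\le t$.
\end{theorem}

We will show that a nonzero $\Delta$ is nonzero at one of a list of standard pairs, indexed by partitions. We then subtract functions $\Phi$ until no such value is left.

\subsection{The Weil representation}
The group $\SL_2(E_0)$ acts on distributions on $W$. The upper unipotent element $n(b)$ multiplies by $\psi(\xi(b))$, and the Weyl element acts by $\pm\CF$. Write $n^-(b)$ for the lower unipotent elements.

\begin{lemma}\label{lem:Weil}
Let $\Psi\ne0$ be a locally integrable $E^1$-invariant function on $W$, fixed by $n(\mathfrak b)$ and $n^-(\mathfrak b')$ for lattices $\mathfrak b,\mathfrak b'\subset E_0$.
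\begin{enumerate}
\item All products $bb'$ with $b\in\mathfrak b$ and $b'\in\mathfrak b'$ are integral.
\item If $\mathfrak b=\alpha O_{E_0}$ and $\mathfrak b'=\alpha^{-1}O_{E_0}$, then $\Psi$ is a multiple of $\Theta_\alpha=\sum1_L$, where $L$ runs over the $O_E$-lattices with $L^\vee=\alpha L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stabilizer of $\Psi$ is open. If $bb'$ is not integral in $E_{0,i}$, then $n(b)n^-(b')$ is hyperbolic in that factor. An open subgroup of $\SL_2(E_{0,i})$ normalized by a hyperbolic element contains two opposite unipotent subgroups, so it is the whole group. Then $\Psi$ is supported on a quadric, and hence is zero.

(2) We may assume that $\alpha=1$ and that $E_0$ is a field. In the inert case, $\Psi$ and $\CF\Psi$ are supported on the maximal integral lattice. This lattice must then be self-dual, and $\Psi$ is constant on it. In the split case, a partial Fourier transform turns the action of $\SL_2$ into the linear action on $E_0^2$, and that of $E^1$ into dilation. So the translates of one function $1_L$ span the $\SL_2(O_{E_0})$-invariant Schwartz functions. Thus $\Psi$ is unique up to a scalar.
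\end{proof}

\subsection{Standard pairs}
Fix $m\geq1$. The residue field of $w_{1/m}$ is $\BF_q(x)$, where $x=T^m/\varpi$. Let $P$ have all slopes at least $1/m$. Its \emph{residual polynomial} $H$ is the monic polynomial with $H(0)\ne0$ such that $P/T^N$ reduces to $H/x^{\deg H}$.

The order $R'=R_0[x]$ has one local factor $R'_f$ for each irreducible $f\mid H$, and one more for the slopes greater than $1/m$, if any. Let $\CO_f$ be the completed local ring of $O[T,x]$ at $(\varpi,T,f)$. It is regular, with parameters $T$ and $f(x)$, and $R'_f=\CO_f/(P/T^N)$.

Put $\vartheta=T^\delta$ if $m>\delta$, and $\vartheta=\varpi$ if $m\le\delta$. Put $\alpha=\vartheta/\varpi$. For each $D\geq1$, fix a pair $(h_{m,D},\xi_{m,D})$ of rank $mD$ with the following properties. All slopes are $1/m$, and $H$ is irreducible, so that $R'$ is a discrete valuation ring with uniformizer $T$. The form $\xi_{m,D}$ generates $\Hom_O(\alpha R',O)$.

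For a partition $\lambda$ in which $m$ has multiplicity $D_m$, the \emph{standard pair} is
\[
x_\lambda=\Bigl(\prod_mh_{m,D_m},\ \sum_m\xi_{m,D_m}\Bigr).
\]
Its \emph{head} is the partition $(\max(\lambda_i-\delta,0))_i$, and its \emph{tail} is $(\min(\lambda_i,\delta))_i$.

For the induction we weaken the hypotheses. A \emph{system of the first kind} is $(\Delta,\Delta^\vee)$ as in Theorem \ref{thm:unc}, except that (ii) need only hold up to a nonzero factor, and (iii) need only hold for the supports. A \emph{system of the second kind} lives in one rank, and has $\Delta^\vee=\Delta$. It is locally constant and (M1)-invariant, and it satisfies (ii) up to sign. Its support lies in $\{A\in O[T]\}$ and is stable under (M2) for $C\in\varpi O[[T]]$.

\begin{proposition}\label{prop:peel}
Consider a system of the first kind in which some slope less than $1/\delta$ occurs, or a nonzero system of the second kind and of positive rank. Then the smallest slope that occurs is $1/m$ for an integer $m$. In the second case assume that $m\le\delta$. Let $D$ be the largest degree of a residual polynomial that occurs. For pairs $(P_2,\xi_2)$ with all slopes greater than $1/m$, put
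\[
\Delta_2(P_2,\xi_2)=\Delta(h_{m,D}P_2,\ \xi_{m,D}+\xi_2),
\]
and put $\Delta_2=0$ on the other pairs. Then $\Delta_2$ is nonzero, and it is part of a system of the same kind.
\end{proposition}

\begin{proof}
Call a pair \emph{active} if it lies in one of the two supports, and keep track of which one. By local constancy, we may perturb an active pair to make $P$ separable. We do so whenever we use (ii). Put $\vartheta=T^\delta$ for the first kind and $\vartheta=\varpi$ for the second. To an active pair attach the rational function
\[
\phi=\vartheta\xi\ \text{ for }\Delta,\qquad \phi=\varpi^2\vartheta^{-1}\xi\ \text{ for }\Delta^\vee .
\]

Each active pair has an active \emph{neighbor} $(P',\phi')$, defined as follows. For the second kind, apply (M2) with $C=\vartheta$. For the first kind and $\Delta^\vee$, apply (M3) with $\chi=T^\delta$. For the first kind and $\Delta$, apply (M2) with $C=\vartheta$ if it is defined. If it is not, then by (i), $A$ is a unit times a distinguished polynomial of degree $N-\delta$. Remove the unit by (M1), and apply the inverse of (M3).

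Up to a unit of $O[[T]]$, the ratio $(P'/T^{N'})/(P/T^N)$ is $\phi$ in the last case, and $1+\phi$ in the others.

\emph{Step 1: the smallest slope.} The smallest slope $\sigma$ exists. For the first kind this is because (i) bounds the number of slopes below any given number less than $1/\delta$. Every active pair has $w_\sigma(P/T^N)=0$. Applying this to a neighbor gives $w_\sigma(\phi)\ge0$. Now expand $\xi$ in powers of $T^{-1}$. We find that $\xi(b)\in O$ for every polynomial $b$ with
\[
w_\sigma(b)>w_\sigma(\alpha)-\sigma\ \text{ for }\Delta,\qquad w_\sigma(b)>-w_\sigma(\alpha)-\sigma\ \text{ for }\Delta^\vee .
\]
So $\Delta$ is fixed by $n(b)$ for the first set of $b$, and by $n^-(b)$ for the second. The values of $w_\sigma$ on monomials fill $\BZ+\BZ\sigma$. If $1/\sigma$ were not an integer, we could choose one monomial of each sort with $w_\sigma(bb')<0$. This contradicts Lemma \ref{lem:Weil}(1). So $\sigma=1/m$.

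It follows that for each $f\mid H$, and with the other components of $u$ fixed, $\Delta$ is fixed by $n(\alpha R_f')$ and $n^-(\alpha^{-1}R'_f)$. The same holds for $\Delta^\vee$, with $\alpha^{-1}$ in place of $\alpha$. We make this replacement in the rest of this step when the pair belongs to $\Delta^\vee$.

The reduction $\bar\phi\in\BF_q(x)$ has no pole at $\infty$, and its poles away from $0$ are bounded by $H$. For $b\in R'_f$, comparing Laurent expansions gives
\[
\xi(\varpi\alpha T^{-1}b)\equiv\Res_f(\bar b\,\bar\phi\,dx/x)\pmod\varpi .
\]
Hence $\bar\phi$ has no pole at $f$ exactly when $\xi$ is integral on $T^{-1}\alpha R_f'$. It has a \emph{full} pole, of order $\operatorname{ord}_fH$, exactly when $\xi$ generates $\Hom_O(\alpha R'_f,O)$. Lemma \ref{lem:Weil}(1) now gives:
\begin{equation}\label{eq:pole}
\begin{gathered}
\text{by changing only the $f$-component of $\xi$,}\\
\text{we can reach an active pair with a pole at $f$.}
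\end{gathered}
\end{equation}

\emph{Step 2: full poles.} For a neighbor, $\bar\phi'$ is a fractional linear function of $\bar\phi$, and its poles are disjoint from those of $\bar\phi$. Passing to a neighbor preserves $\deg\bar\phi$. It also preserves the \emph{excess} divisor $\operatorname{div}H-\operatorname{poles}(\bar\phi)$ on $\mathbb G_m$. At least one of the two functions has no pole at $0$, so $\deg\bar\phi\le D$. Here $D$ is finite, by (i) for the first kind.

Choose an active pair with $\deg\bar\phi$ maximal. Suppose that its excess contains $f$. Then the pair or its neighbor has no pole at $f$, and \eqref{eq:pole} raises the degree. So the excess is zero. After passing to a neighbor, there is also no pole at $0$. We now have full poles at all $f$, and $D':=\deg H=\deg\bar\phi\geq1$. We carry out Steps 3--5 with $D'$ in place of $D$, and show in Step 6 that $D'=D$.

Write $P=P_1P_2$ and $\xi=\xi_1+\xi_2$, where $P_1$ has the slopes equal to $1/m$. In the variable $\xi_1$, the function $\Delta$ is fixed by $n(\alpha)n^-(-\alpha^{-1})n(\alpha)$. So the two supports have the same projection to $\xi_1$, up to the factor $\alpha^2$. We may therefore assume that our pair belongs to $\Delta$.

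\emph{Step 3: a maximal order.} Consider the $f$ for which $R'_f$ is regular. By Lemma \ref{lem:Weil}(2), the pair stays active if we multiply these components of $\xi$ by $\varpi^2$. This removes the poles at these $f$. Then apply (M2) with $C=T\vartheta$. It adds $T\cdot\phi P/T^N$ to the local equation $P/T^N$. At a regular $f$, the added term lies in the square of the maximal ideal. At the other $f$, it is $T$ times a unit. So $H$ is unchanged, and all the $R'_f$ become regular.

For any active $P$ with these two properties, Lemma \ref{lem:Weil}(2) gives
\begin{equation}\label{eq:prod}
\Delta(P,\xi_1+\xi_2)=\Theta_\alpha(\xi_1)\,\Delta(P,\xi_1^0+\xi_2),
\end{equation}
where $\xi^0_1$ is any choice with full poles. The same holds for $\Delta^\vee$, with $\Theta_{\alpha^{-1}}$. By continuity, $P_2$ need not be separable here. Write $\phi=\phi_1+\phi_2$ accordingly. Since $D'$ is maximal, $\bar\phi_2$ is constant for every active pair with this $P$.

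\emph{Step 4: the standard polynomial.} Put $h=h_{m,D'}$, and suppose that $P_1\neq h$. Let $j$ be the valuation of $P_1/T^{mD'}$ in the discrete valuation ring attached to $h$. Take an active pair with polynomial $P$, belonging to $\Delta^\vee$ if $j=0$ and to $\Delta$ if $j>0$. Keep $\xi_2$, and determine $\xi_1$ by
\[
1+T^j(\phi_1+\phi_2)\equiv0\pmod h .
\]
The term $T^j\phi_2$ reduces to zero. For $j=0$ this holds because $\bar\phi_2$ is constant and vanishes at $\infty$. So $\phi_1P_1/T^{mD'}$ is a unit modulo $h$, and Euclidean division gives $w_{1/m}(\phi_1)\geq0$.

If $j=0$, then $H$ is prime to the residual polynomial $H_h$ of $h$, and $\bar\phi_1=H_h/H-1$. If $j>0$, then $H=H_h$ is irreducible. In both cases $\bar\phi_1$ has full poles, so the pair is active by \eqref{eq:prod}. Pass to the neighbor if $j=0$, and apply (M2) with $C=T^j\vartheta$ if $j>0$. The new polynomial has $P_1=h$. Thus $\Delta_2\ne0$.

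\emph{Step 5: the new system.} Define $\Delta_2^\vee$ in the same way, using $\alpha^2\xi_{m,D'}$. The dual relation follows from \eqref{eq:prod}. The support conditions follow by letting $\xi_1$ tend to $0$ within the support of $\Theta$.

Now consider a move, or an inverse move, which takes an active $(P_2,\xi_2)$ to $(P_2',\xi_2')$. Since $\bar\phi_2$ is constant, the slopes of $P_2'$ are still greater than $1/m$. Apply the same move to $(hP_2,\xi_1+\xi_2)$, and let $\xi_1\to0$. For the inverse of (M3), first normalize the numerator by a unit close to $1$. The resulting polynomials tend to $hP_2'$, and the second components of the forms tend to $\xi_2'$. Eventually \eqref{eq:prod} applies to them. So the pairs stay active when their first components are replaced by forms tending to $\xi_{m,D'}$, or to $\alpha^2\xi_{m,D'}$ for $\Delta^\vee$. By local constancy, $(P'_2,\xi_2')$ is active.

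\emph{Step 6: $D'=D$.} Start from an active pair with $\deg H=D$. If the excess contains an $f$ which is not a pole, use \eqref{eq:pole}. This lowers the degree of the excess and raises $\deg\bar\phi$ by the same amount. If the excess contains an $f$ which is a pole, pass first to a neighbor. The sum of $\deg\bar\phi$ and the degree of the excess never changes, and it starts at a value at least $D$. We end with zero excess, so $D'\geq D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unc}]
Suppose that $\Delta\ne0$. Apply Proposition \ref{prop:peel} until no slope less than $1/\delta$ is left. By (i) this takes at most $t$ steps. The parts removed give a head $\mu$ with $|\mu|\le t$. By the choice of $m$ and $D$ at each step, $\Delta$ vanishes at all standard pairs whose head is lexicographically greater than $\mu$.

In the remaining system, (M3) gives $w_{1/\delta}(\varpi^2T^{-\delta}\xi)\geq0$ on the support of $\Delta^\vee$. So $\xi$ is integral on both supports. The function $\Delta$ is then fixed by $n(1)$ and $n^-(1)$, so $\CF\Delta=\pm\Delta$. Hence each rank gives a system of the second kind. If it is nonzero, Proposition \ref{prop:peel} finds a standard pair in its support. By (M3), it is then nonzero in the next rank as well. We have shown:
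\begin{quote}
$(*)$ A nonzero $\Delta$ is nonzero at some standard pair. Let $\mu$ be the greatest head of such a pair. If $\mu$ occurs in rank $N$, then it occurs in rank $N+\delta$.
\end{quote}

Let $\nu'$ have all parts less than $\delta$. By Proposition \ref{prop:moves} and \eqref{eq:Phi}, the function
\begin{equation}\label{eq:family}
\sum_{k\geq0}q^{-k|\mu|}\,\Phi_{\mu,\,\delta^k\cup\nu'}
\end{equation}
satisfies the hypotheses of the theorem. Here $\delta^k\cup\nu'$ has $k$ extra parts equal to $\delta$.

By Proposition \ref{prop:moves}(3), $\Phi_{\mu,\mu'}(x_\lambda)\neq0$ implies $\lambda\le\mu+\mu'$ in the dominance order. If the parts of $\mu'$ are at most $\delta$, the head of $\lambda$ is then at most $\mu$. On the other hand, if $\mu$ and $\mu'$ are the head and tail of $\lambda$, then $\Phi_{\mu,\mu'}(x_\lambda)>0$. Indeed, the maximal order is then a vertex lattice $L$ for which $L^\vee/L$ and $L/\varpi L^\vee$ have Jordan types $\mu$ and $\mu'$.

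By this triangularity, for each $N$ some combination $\Phi$ of the functions \eqref{eq:family} agrees with $\Delta$ at the standard pairs of rank $N$ and head $\mu$. By $(*)$ for $\Delta-\Phi$, it also agrees in lower ranks. The possible coefficients of the functions which are nonzero in rank $N$ form a nonempty finite-dimensional affine space. These spaces have a nonempty inverse limit. So one combination, finite in each rank, works for all $N$.

Subtracting it lowers the greatest head. There are finitely many heads of size at most $t$, so the process ends with zero.
\end{proof}

\section{The end of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:descent} and \ref{prop:linear} and Lemma \ref{lem:Hall}, it suffices to show that $\Delta_\bm=\Int^+_\bm+\partial O^+_\bm$ vanishes for every type $\bm$. Put
\[
\Delta=\sum_{k\in\BZ}(-q^{-t})^k\Delta_{\bm+k\mathbf e},\qquad
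\Delta^\vee=\sum_{k\in\BZ}(-q^{-t})^{k+1}\Delta^\vee_{\bm+k\mathbf e}.
\]
The $k$-th terms live in rank $n+k\delta$, and all the types have the same $t$. The hypotheses of Theorem \ref{thm:unc} hold by Proposition \ref{prop:moves} and Theorem \ref{thm:dual}. So $\Delta_\bm$ is a linear combination of the $\Phi_{\nu,\nu'}$ with $|\nu|\le t$.

Apply the same result to the dual lattice. It shows that $\Delta_\bm^\vee(P,\varpi^{-1}A)$ is a linear combination of the $\Phi_{\nu',\nu}(P,A)$ with $|\nu'|\le n-t$. By Theorem \ref{thm:dual} and \eqref{eq:Phi}, $\Delta_\bm$ is then also a linear combination of the $\Phi_{\nu,\nu'}$ with $|\nu|\geq t$.

By Lemma \ref{lem:indep}, only terms with $|\nu|=t$ occur. They are supported on pairs with the parity of $t$, whereas $\Delta_\bm$ is supported on pairs of the other parity. Hence $\Delta_\bm=0$.
\end{proof}

\end{document}
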